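\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\diam}{diam}
\def\E{\mathsf{E}}
\def\P{\mathsf{P}}
\def\eps{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{Example}{Example}[section]
\numberwithin{equation}{section}

\title{\textbf{Steady states for Toda and Lennard-Jones chains between two heat baths}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite chain of particles with a repulsive core and bounded attraction, coupled at its ends to heat baths at arbitrary temperatures, has a unique invariant measure and converges to it exponentially fast. The result covers the Toda, Morse and Lennard-Jones chains of any length and with any masses, both under a positive pressure and between fixed walls.
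\end{abstract}

\section{Introduction}

The existence of a nonequilibrium steady state is well understood for chains of particles joined by stiff polynomial springs. Much less is known for interatomic forces, which are strongly repulsive at short distances and weak at long ones. In this article we construct the steady state for such chains and show that it attracts every initial condition at an exponential rate.

The basic example is the Toda chain, with the potential
\begin{equation}\label{toda}
V(r)=e^{-r}+r
\end{equation}
between neighbours and a Langevin bath at each end. If the two temperatures agree, the Gibbs measure is invariant. If they differ, there is no formula for an invariant measure, and one has to show that energy does not accumulate in the bulk, where there is no friction. Two features make this difficult.

The first is \textit{fragmentation}. The force across a stretched bond is bounded, so the chain can fall apart into distant clusters. It then stores an arbitrarily large energy, while the baths remove only a bounded amount per unit time. This amount competes on equal terms with the heat that the baths supply.

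The second is the presence of \textit{collisions}. A compressed bond exerts a very large force for a very short time. Free flights and collisions take place on unrelated scales, so no single rescaling describes the dynamics at high energy.

Toda and Lennard-Jones chains are standard models in the numerical study of heat conduction \cite{Hat,LLP}, and the existence of a steady state is the first mathematical question about any such model \cite{BLR}. To our knowledge it has remained open for these chains, with free as well as with fixed ends. We settle both cases.

Let us recall the earlier work. Harmonic chains were solved in \cite{RLL}. Steady states of anharmonic chains were constructed by Eckmann, Pillet and Rey-Bellet \cite{EPR} and by Eckmann and Hairer \cite{EH}, and exponential convergence was proved by Rey-Bellet and Thomas \cite{RT}; see also \cite{Car}. The closest general result is due to Cuneo, Eckmann, Hairer and Rey-Bellet \cite{CEHR}. It requires an interaction that is asymptotically homogeneous of degree at least two and dominates the pinning. The proofs in \cite{RT,CEHR} show by scaling that the energy dissipated in a fixed time tends to infinity with the initial energy. For \eqref{toda} with free ends this is false, see Example~\ref{E:bounded}.

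Slow dissipation has been overcome for three strongly pinned oscillators \cite{HM} and for three or four rotors \cite{CEP,CE}, by expansions specific to short chains. Lennard-Jones and Coulomb forces are treated in \cite{HeM,LM}, but there every particle is subject to friction and noise.

Our argument resembles an idea of Butkovsky and Scheutzow \cite{BS} from the theory of delay equations. They showed that an inward drift condition of Veretennikov--Khasminskii type needs to be verified only on trajectory segments of moderate diameter, provided that the Lyapunov function decreases on the other segments for a separate reason. Seen from its two end particles, a chain is a system with memory, and we make a similar split according to the diameter of the segments traced by these particles. In \cite{BS} a large diameter is handled by a penalty in the Lyapunov function. Here friction supplies the penalty, because a large diameter costs energy.

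The main work concerns segments of moderate diameter. Since attraction is bounded, the length of a bond is almost a concave function of time, whatever collisions take place. This lets us pass information from the end of the chain inwards, one bond at a time. We find that at high energy the end particle belongs to a cluster of bounded energy, which is pulled by an almost constant force. Such a cluster drifts through its bath and loses energy to it. The averaging over the stationary laws of clusters is in the spirit of the induced chains of \cite{FMM}.

Our constants are not explicit, so we obtain no information on the dependence on the length of the chain. Strongly pinned chains and rotors are not covered.

Section~\ref{S:2} states the results, Section~\ref{S:3} applies them to specific potentials and shows that a positive pressure is needed, and Section~\ref{S:4} contains the proofs.

\section{Main results}\label{S:2}

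Fix $n\ge2$, masses $m_1,\dots,m_n>0$, friction coefficients $\gamma_1,\gamma_n>0$ and temperatures $T_1,T_n>0$. Let $W_1,W_n$ be independent standard Brownian motions. Put $w_i:=\sqrt{2\gamma_iT_i}\,W_i$ for $i\in\{1,n\}$, and $\gamma_i:=0$, $w_i:=0$ for $1<i<n$. We study the system
\begin{equation}\label{main}
dq_i=v_i\,dt,\qquad m_i\,dv_i=(F_i-F_{i-1})\,dt-\gamma_iv_i\,dt+dw_i,\qquad 1\le i\le n,
\end{equation}
where $r_i:=q_{i+1}-q_i$ is the length of the $i$th bond and $F_i:=V_i'(r_i)$ is its tension. We consider two boundary conditions.

\textit{Free ends.} The bonds are $1,\dots,n-1$, and $F_0=F_n=0$. The state is $x=(r_1,\dots,r_{n-1},v_1,\dots,v_n)$. If $V_i(r)=U(r)+\sigma r$, this is the chain with interaction $U$ under the external pressure $\sigma$.

\textit{Fixed ends.} We set $q_0=0$, $q_{n+1}=\ell$, and the bonds are $0,\dots,n$. The state is $x=(q_1,\dots,q_n,v_1,\dots,v_n)$.

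In both cases the state space consists of all $x$ for which every $r_i$ lies in the domain of $V_i$. The potentials satisfy the following conditions.

\begin{Assumption}[Repulsive core]\label{A:1}
Each $V_i$ is a smooth function on $(a_i,\infty)$, where $-\infty\le a_i<\infty$, and
\[
V_i(r)\to+\infty,\qquad V_i'(r)\to-\infty\qquad\text{as }r\downarrow a_i.
\]
For every $r>a_i$ there is $l\ge2$ with $V_i^{(l)}(r)\ne0$.
\end{Assumption}

\begin{Assumption}[Bounded attraction]\label{A:2}
The limits $\sigma_i:=\lim_{r\to\infty}V_i'(r)$ exist and belong to $(0,\infty)$.
\end{Assumption}

Under these assumptions the $V_i$ are bounded below, and we normalize them to be nonnegative. The energy
\[
H(x):=\sum_{i=1}^n\frac{m_iv_i^2}2+\sum_{\text{bonds }i}V_i(r_i)
\]
has compact sublevel sets, and \eqref{main} has a unique global solution $X=(X_t)_{t\ge0}$; see \eqref{ito} below. We write $P_t$ for its transition kernel. Invariant measures are always probability measures. Put $T_*:=\max(T_1,T_n)$, and for a signed measure $\mu$ let
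\[
\|\mu\|_\theta:=\int e^{\theta H}\,d|\mu|.
\]
This norm dominates the total variation norm.

\begin{Theorem}\label{T:1}
Consider the chain with free ends under Assumptions \ref{A:1} and \ref{A:2}. It has a unique invariant measure $\pi$, and $\pi$ has a smooth density. For every sufficiently small $\theta>0$ we have $\|\pi\|_\theta<\infty$, and there are $C,\lambda>0$ such that
\begin{equation}\label{conv}
\|P_t(x,\cdot)-\pi\|_\theta\le Ce^{\theta H(x)}e^{-\lambda t}\qquad\text{for all $x$ and all }t\ge0.
\end{equation}
\end{Theorem}

The positivity of $\sigma_i$ is the analogue of the Veretennikov--Khasminskii condition: the restoring force may be bounded, but it does not vanish at infinity. The pressure may be arbitrarily small compared with the temperatures and with their difference. The potentials need not be convex or identical, and there is no upper bound on the steepness of the core.

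The mechanism can be seen on a single particle. Suppose that the first bond is very long. Then the first particle feels the constant force $\sigma_1$, and its velocity relaxes to a Gaussian law with mean $\sigma_1/\gamma_1$ and variance $T_1/m_1$. The variance exactly balances the heat supplied by the bath, and the mean causes a net loss of energy at rate $\sigma_1^2/\gamma_1$. We show that every typical trajectory of high energy loses energy in this way, possibly with a cluster in place of the particle.

Between fixed walls the first particle can be squeezed from both sides. To exclude this we need to know the shape of the core.

\begin{Assumption}[Fixed ends]\label{A:3}
All bonds have the same potential $V$ on $(a,\infty)$, and $\ell>(n+1)a$. For some $c_0,c_1>0$ and $\alpha>2$, one of the following holds as $r\downarrow a$:
\begin{align*}
&a=-\infty\quad\text{and}\quad V'(r)\sim-c_0e^{-c_1r};\\
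&a>-\infty\quad\text{and}\quad V'(r)\sim-c_0(r-a)^{-\alpha-1}.
\end{align*}
\end{Assumption}

\begin{Theorem}\label{T:2}
Consider the chain with fixed ends under Assumptions \ref{A:1}, \ref{A:2} and \ref{A:3}. Then the conclusions of Theorem~\ref{T:1} hold for every $\theta\in(0,1/T_*)$.
\end{Theorem}

With fixed ends, adding a linear function to $V$ does not change \eqref{main}. So the sign of the limit in Assumption~\ref{A:2} is no restriction in this case. The range of $\theta$ cannot be enlarged in general, as the Gibbs measure shows when $T_1=T_n$.

\medskip
\textbf{Convention on constants.} The letter $C$ stands for a positive number that can differ between occurrences. It may depend on the parameters of the chain and on the quantities fixed in the statement being proved, but never on the solution.

\section{Examples and Counterexamples}\label{S:3}

We first check the assumptions for the usual potentials. The last condition of Assumption~\ref{A:1} holds for every analytic function that is not affine.

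\begin{Example}
Let $a=-\infty$ and $\sigma>0$. The Toda and Morse potentials
\[
V(r)=e^{-r}+\sigma r,\qquad V(r)=e^{-2r}-2e^{-r}+\sigma r
\]
satisfy Assumptions \ref{A:1} and \ref{A:2} and the first alternative of Assumption~\ref{A:3}. Both theorems apply, for every $\ell\in\R$ in the case of fixed ends. The masses are arbitrary, so the diatomic Toda chain of \cite{Hat} and chains with disordered masses are included. Integrability plays no role.
\end{Example}

\begin{Example}
Let $a=0$ and $\sigma>0$. The Lennard-Jones potential
\[
V(r)=r^{-12}-2r^{-6}+\sigma r
\]
satisfies Assumptions \ref{A:1} and \ref{A:2} and the second alternative of Assumption~\ref{A:3}. Both theorems apply, for every $\ell>0$ in the case of fixed ends. Theorem~\ref{T:1} also covers the weaker cores $V(r)=r^{-1}+\sigma r$ and $V(r)=-\log r+\sigma r$.
\end{Example}

The next example shows why the method of \cite{RT,CEHR} cannot give Theorem~\ref{T:1}.

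\begin{Example}\label{E:bounded}
Take free ends, and let $x_j$ be the state with all $v_i=0$ and all $r_i=j$. Then $H(x_j)\to\infty$. Fix $t>0$. As long as all bonds are longer than $j/2$, the forces are bounded uniformly for large $j$, so the velocities and displacements up to time $t$ are tight. Hence, with probability tending to one, no bond becomes shorter than $j/2$ before time $t$. The dissipated energy $\int_0^t(\gamma_1v_1^2+\gamma_nv_n^2)\,ds$ is therefore tight as $j\to\infty$. Moreover, by \eqref{ito} below, the drift of $H$ at $x_j$ is strictly positive.
\end{Example}

Finally, the positivity of the pressure cannot be dropped.

\begin{Example}
Consider the Toda chain with free ends, $V(r)=e^{-r}+\sigma r$, where $\sigma\le0$. It differs from the chain with potential \eqref{toda} by constant forces on the end particles, so its solutions are global. Suppose that it has a stationary solution, and write $\Delta$ for the increment over $[0,t]$. Summing the equations \eqref{main} gives
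\[
\gamma_1\Delta q_1+\gamma_n\Delta q_n=\Delta\Bigl(w_1+w_n-\sum_im_iv_i\Bigr),\qquad
\Delta q_n-\Delta q_1=\Delta\sum_ir_i.
\]
By stationarity both right-hand sides are $o(t)$ in probability, and hence so is $\Delta q_1$. The equation for $v_1$ then shows that $t^{-1}\int_0^tF_1\,ds\to0$ in probability. But $F_1<0$, so by the ergodic theorem this average has an almost sure limit in $[-\infty,0)$. This is a contradiction. Thus the Toda chain with free ends has a steady state if and only if $\sigma>0$.
\end{Example}

\section{Proofs of Theorems \ref{T:1} and \ref{T:2}}\label{S:4}

Assumptions \ref{A:1} and \ref{A:2} are in force throughout. They give a number $\bar F>0$ such that
\begin{equation}\label{oneside}
F_i\le\bar F,\qquad 0\le i\le n,
\end{equation}
for both boundary conditions. Section~\ref{S:41} collects the tools common to both theorems, which are then proved in Sections \ref{S:42} and \ref{S:43}.

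\subsection{General tools}\label{S:41}

Put
\[
\kappa:=\frac{\gamma_1T_1}{m_1}+\frac{\gamma_nT_n}{m_n},\qquad
A_t:=\int_0^t(\gamma_1v_1^2+\gamma_nv_n^2)\,ds.
\]
By It\^o's formula,
\begin{equation}\label{ito}
H(X_t)=H(X_0)+\kappa t-A_t+M_t,\qquad \langle M\rangle_t\le2T_*A_t,
\end{equation}
where $M$ is a continuous local martingale. In particular, there is no explosion.

For a function $f$ on an interval $J$ let $\diam_Jf:=\sup_Jf-\inf_Jf$. We define the diameter of a segment of a solution by
\[
D_J:=\max\{\diam_Jq_1,\ \diam_Jq_n,\ \diam_Jw_1,\ \diam_Jw_n\}.
\]
The last two entries do not depend on the initial condition. For the first two, the Cauchy--Schwarz inequality gives
\begin{equation}\label{diamA}
\gamma_i(\diam_{[s,t]}q_i)^2\le(t-s)(A_t-A_s),\qquad i\in\{1,n\}.
\end{equation}
So an end particle can trace a segment of large diameter only if $A$ is large. The following standard estimate, compare \cite{RT,CEHR}, turns this into a gain for the Lyapunov function $e^{\theta H}$.

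\begin{Lemma}\label{L:exp}
Let $p>1$, $p':=p/(p-1)$ and $0<\theta\le1/(pT_*)$. Then
\begin{equation}\label{expest}
\E_xe^{\theta H(X_t)}\le e^{\theta H(x)+\theta\kappa t}\Bigl(\E_xe^{-p'\theta(1-p\theta T_*)A_t}\Bigr)^{1/p'}.
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{ito},
\[
e^{\theta(M_t-A_t)}\le e^{\theta M_t-p\theta^2\langle M\rangle_t/2}\,e^{-\theta(1-p\theta T_*)A_t}.
\]
The $p$th power of the first factor is a positive local martingale that starts at one. Apply H\"older's inequality.
\end{proof}

Next we reduce both theorems to a Lyapunov inequality. This step follows a known route. The use of the Gibbs measure to obtain irreducibility is due to Hairer \cite{Hai}.

\begin{Proposition}\label{P:harris}
Consider either boundary condition and let $\theta\in(0,1/T_*)$. Suppose that for some $t_0>0$
\begin{equation}\label{lyap}
\limsup_{H(x)\to\infty}e^{-\theta H(x)}\,\E_xe^{\theta H(X_{t_0})}<1.
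\end{equation}
Then there is a unique invariant measure $\pi$. It has a smooth density, $\|\pi\|_\theta<\infty$, and \eqref{conv} holds.
\end{Proposition}
\begin{proof}
\textit{Smoothness.} Let $Y_0$ be the drift vector field. Let $Q_i$ be the constant vector field that displaces the $i$th particle. Near a given point, let $\mathcal M$ be the smallest module of vector fields over the smooth functions that contains $\partial_{v_1}$ and is closed under brackets and under $[\,\cdot\,,Y_0]$.

Suppose that $\partial_{v_1},\dots,\partial_{v_i}\in\mathcal M$. Since $[\partial_{v_i},Y_0]=Q_i-(\gamma_i/m_i)\partial_{v_i}$, we have $Q_i\in\mathcal M$. If $i<n$, then bracketing $Y_0$ with $Q_i$ a total of $l-1$ times gives
\[
\pm m_{i+1}^{-1}V_i^{(l)}(r_i)\,\partial_{v_{i+1}}
\]
modulo $\partial_{v_1},\dots,\partial_{v_i}$. By Assumption~\ref{A:1}, $\partial_{v_{i+1}}\in\mathcal M$ on a smaller neighbourhood. So the parabolic H\"ormander condition holds, and only the left bath is needed for it. By H\"ormander's theorem \cite{Hor,IK}, invariant measures have smooth densities, and $P_t(x,dy)$ has a density that is jointly smooth in $(x,y)$ for $t>0$. In particular $P_t$ is strong Feller.

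\textit{Irreducibility.} We claim that for every $t>0$, every $x$ and every nonempty open set $O$ there is $k\ge1$ with $P_{kt}(x,O)>0$. The noise is additive, so the solution is a continuous function of $(w_1,w_n)$ on the open set of noise paths for which it exists. Wiener measure has full support. Hence the claim does not depend on the temperatures, and we may take $T_1=T_n=T$.

The Gibbs measure $\mu\propto e^{-H/T}dx$ is then finite and annihilates the generator on $C_c^\infty$. The martingale problem is well posed, so $\mu$ is invariant by Echeverr\'ia's theorem \cite[Theorem~4.9.17]{EK}. If $P_t\I_B=\I_B$ $\mu$-almost everywhere, then the continuous function $P_t\I_B$ takes only the values $0$ and $1$. It is constant, because the state space is connected. Thus $\mu$ is ergodic for $P_t$, and from $\mu$-almost every point the chain with kernel $P_t$ visits $O$. Since $P_t(x,\cdot)\ll\mu$, the claim follows.

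\textit{Convergence.} A strong Feller chain that can reach every open set from every point is irreducible, and its compact sets are petite \cite[Chapter~6]{MT}. This applies to $P_{kt_0}$ for every $k$, so $P_{t_0}$ is also aperiodic. By \eqref{expest},
\begin{equation}\label{growth}
P_te^{\theta H}\le e^{\theta\kappa t}e^{\theta H}.
\end{equation}
Together with \eqref{lyap}, this gives $P_{t_0}e^{\theta H}\le\beta e^{\theta H}+C\I_K$ for some $\beta<1$ and a compact set $K$. The geometric ergodic theorem \cite[Theorems 15.0.1 and 16.0.1]{MT} now yields a unique $P_{t_0}$-invariant measure $\pi$, with $\|\pi\|_\theta<\infty$, and \eqref{conv} for $t\in t_0\mathbb N$. Each $\pi P_s$ is also $P_{t_0}$-invariant and hence equals $\pi$. Finally, \eqref{growth} extends \eqref{conv} to all $t$.
\end{proof}

We turn to segments of moderate diameter. Call a $C^1$ function $f$ on an interval \textit{$B$-concave} if
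\[
f'(t)-f'(s)\le B\qquad\text{for all }s\le t.
\]
There is no restriction on how fast $f'$ may decrease, which is what allows for collisions.

\begin{Lemma}\label{L:conc}
Let $f$ be $B$-concave on $J$.
\begin{enumerate}
\item[(a)] If $[t-\delta,t+\delta]\subset J$, then $|f'(t)|\le B+\delta^{-1}\diam_Jf$.
\item[(b)] If $s<u$ belong to $J$ and $t\in[s,u]$, then
\[
f(t)\ge\frac{u-t}{u-s}f(s)+\frac{t-s}{u-s}f(u)-B(u-s).
\]
\end{enumerate}
\end{Lemma}
\begin{proof}
The mean slope of $f$ on $[t-\delta,t]$ is at least $f'(t)-B$, and its mean slope on $[t,t+\delta]$ is at most $f'(t)+B$. This gives (a). For (b), let $s<t<u$, and let $z_1,z_2$ be the mean slopes on $[s,t]$ and $[t,u]$. Then $z_1-z_2\ge-B$, and $f(t)$ exceeds the linear interpolation by $(u-t)(t-s)(z_1-z_2)/(u-s)$.
\end{proof}

For $1\le k\le n$ we describe the first $k$ particles by
\[
y^k:=(v_1,\dots,v_k,r_1,\dots,r_{k-1})\in E_k:=\R^k\times\prod_{1\le i<k}(a_i,\infty).
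\]
Their energy
\[
H_k(y^k):=\sum_{i=1}^k\frac{m_iv_i^2}2+\sum_{1\le i<k}V_i(r_i)
\]
has compact sublevel sets in $E_k$. From now on $N:=2n$.

The next lemma is the key estimate. It is deterministic, so we are free to shift time.

\begin{Lemma}\label{L:rigid}
For all $D,\rho>0$ there is $C>0$ with the following property. Consider a solution on $[-N,N]$, with either boundary condition, such that
\[
D_{[-N,N]}\le D,\qquad\int_{-N}^N|F_0|\,dt\le D.
\]
Let $1\le k\le n$, and suppose that $r_i(0)\le\rho$ for $1\le i<k$. Then
\begin{equation}\label{rig1}
H_k(y^k(0))\le C.
\end{equation}
If $k<n$, then in addition
\begin{equation}\label{rig2}
r_k(t)\ge\tfrac12r_k(0)-C,\qquad t\in[0,1].
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{main}, for $s\le t$ in $[-N,N]$,
\begin{equation}\label{impulse}
m_i(v_i(t)-v_i(s))=\int_s^t(F_i-F_{i-1})\,du+e_i(s,t),\qquad|e_i(s,t)|\le(1+\gamma_i)D.
\end{equation}
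Combining this with \eqref{oneside}, we obtain two implications, valid on any subinterval $J$:
\begin{align}
\textstyle\int_J|F_{i-1}|\le C\quad&\Longrightarrow\quad q_i\text{ is $C$-concave on }J;\label{imp1}\\
\textstyle\int_J|F_{i-1}|\le C,\ \ \sup_J|v_i|\le C\quad&\Longrightarrow\quad\textstyle\int_J|F_i|\le C.\label{imp2}
\end{align}
For the second one, note that $|F_i|\le2\bar F-F_i$.

Put $N_i:=N+1-2i$ and $J_i:=[-N_i,N_i]$. We prove by induction on $i\le k$ that
\begin{equation}\label{ind}
\sup_{J_i}|v_i|+\int_{J_i}|F_i|\,dt\le C.
\end{equation}
By \eqref{imp1}, $q_1$ is $C$-concave on $[-N,N]$, and its diameter is at most $D$. So Lemma~\ref{L:conc}(a) and \eqref{imp2} give \eqref{ind} for $i=1$.

Suppose that \eqref{ind} holds for some $i\le k$ with $i<n$. Then $N_i\ge3$. By \eqref{imp1} and the bound on $v_i$, the function $r_i=q_{i+1}-q_i$ is $C$-concave on $J_i$. Every unit subinterval of $J_i$ contains a time at which $|V_i'(r_i)|\le C$. By Assumption~\ref{A:1}, at such a time $r_i\ge b$, where $b>a_i$ is a constant. Applying Lemma~\ref{L:conc}(b) to two such times in the outermost unit intervals, we get
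\begin{equation}\label{lower}
r_i(t)\ge-C,\qquad|t|\le N_i-1.
\end{equation}
If $i=k$, then \eqref{rig2} follows from \eqref{lower} and Lemma~\ref{L:conc}(b) with $s=0$, $u=2$.

Let $i<k$. For $|t|\le N_i-1$, Lemma~\ref{L:conc}(b) gives
\[
\rho\ge r_i(0)\ge\tfrac12\bigl(r_i(t)+r_i(-t)\bigr)-C.
\]
With \eqref{lower}, this shows that $|r_i(t)|\le C$ for these $t$. By Lemma~\ref{L:conc}(a), $|\dot r_i|\le C$ on $J_{i+1}$. Hence $|v_{i+1}|\le C$ on $J_{i+1}$, and \eqref{imp2} completes the induction.

It remains to bound $V_i(r_i(0))$ for $i<k$. There is $s\in[0,1]\subset J_{i+1}$ with $r_i(s)\in[b,C]$. Therefore
\[
V_i(r_i(0))\le V_i(r_i(s))+\int_0^1|F_i|\,|\dot r_i|\,dt\le C.
\]
Together with \eqref{ind}, this proves \eqref{rig1}.
\end{proof}

\subsection{Proof of Theorem \ref{T:1}}\label{S:42}

In this section the ends are free, so $F_0=0$. Put
\[
c_*:=\Bigl(\frac1{\gamma_1}+\frac1{\gamma_n}\Bigr)\min_i\sigma_i^2>0.
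\]

For $1\le k<n$, the \textit{$k$-cluster} is the diffusion on $E_k$ obtained from the first $k$ equations of \eqref{main} by replacing $F_k$ with the constant $\sigma_k$. Denote its generator by $\cL_k$ and its transition kernel by $P^k_t$. We have
\begin{equation}\label{clusterH}
\cL_kH_k=\frac{\gamma_1T_1}{m_1}-\gamma_1v_1^2+\sigma_kv_k,\qquad\text{so}\qquad|\cL_kH_k|\le C(1+H_k).
\end{equation}
Thus the cluster does not explode. It satisfies H\"ormander's condition by the computation in Proposition~\ref{P:harris}, and in particular it is Feller.

A cluster may disintegrate and have no invariant measure. We only need to know what an invariant measure looks like if there is one. The argument is a version of the usual entropy dissipation identity.

\begin{Lemma}\label{L:cluster}
Under any invariant measure $\nu$ of the $k$-cluster, $v_1$ is Gaussian with mean $\sigma_k/\gamma_1$ and variance $T_1/m_1$.
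\end{Lemma}
\begin{proof}
Put $u:=\sigma_k/\gamma_1$ and
\[
G:=\sum_{i=1}^k\frac{m_i(v_i-u)^2}2+\sum_{1\le i<k}\bigl(V_i(r_i)-\sigma_kr_i\bigr),\qquad d\mu:=e^{-G/T_1}dy.
\]
The measure $\mu$ may be infinite. Since $\gamma_1u=\sigma_k$, we can write $\cL_k=Z+\mathcal S$, where
\[
\mathcal S:=c\,\partial_{v_1}^2-\frac{\gamma_1}{m_1}(v_1-u)\partial_{v_1},\qquad c:=\frac{\gamma_1T_1}{m_1^2},
\]
and $Z$ is the vector field of the frictionless motion with tensions $F_i-\sigma_k$ and free ends. The field $Z$ is divergence free and $ZG=0$. The operator $\mathcal S$ is symmetric with respect to $\mu$. So the formal adjoint of $\cL_k$ in $L^2(\mu)$ is $\widehat\cL:=-Z+\mathcal S$.

By hypoellipticity, $h:=d\nu/d\mu$ is smooth and $\widehat\cL h=0$. For $\phi(z):=z/(1+z)$ this gives
\[
\widehat\cL\phi(h)=c\,\phi''(h)\,|\partial_{v_1}h|^2.
\]
Let $\psi\ge0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R:=\psi(H_k/R)$ for $R\ge1$. By \eqref{clusterH}, the functions $\cL_k\chi_R$ are uniformly bounded, and they tend to zero pointwise as $R\to\infty$. Since $0\le\phi(h)\le h$, dominated convergence yields
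\[
c\int|\phi''(h)|\,|\partial_{v_1}h|^2\chi_R\,d\mu=-\int\phi(h)\,\cL_k\chi_R\,d\mu\longrightarrow0.
\]
Hence $\partial_{v_1}h\equiv0$. The density of $\nu$ therefore depends on $v_1$ only through the factor $\exp\{-m_1(v_1-u)^2/(2T_1)\}$.
\end{proof}

We can now verify the drift condition on typical segments, that is, at a uniformly chosen time and under the assumption that the diameter is moderate.

\begin{Lemma}\label{L:typical}
For $j>2N$ let $X^j$ be a solution with a deterministic initial condition, and let $S_j$ be an independent time, uniform on $[N,j-N]$. Suppose that
\begin{enumerate}
\item[(i)] $H(X^j_{S_j})\to\infty$ in probability;
\item[(ii)] the diameters $D_j:=D_{[S_j-N,S_j+N]}$ of $X^j$ form a tight sequence.
\end{enumerate}
Then along a subsequence $(v_1(S_j),v_n(S_j))$ converges in law to a random vector $(\bar v_1,\bar v_n)$ in $\R^2$ such that
\[
\E(\gamma_1\bar v_1^2+\gamma_n\bar v_n^2)\ge\kappa+c_*.
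\]
\end{Lemma}
\begin{proof}
We omit the index $j$ from the coordinates of $X^j$. Embed the state space into the compact space $[-\infty,\infty]^n\times\prod_i[a_i,\infty]$. Pass to a subsequence along which $X^j_{S_j}$ converges in law to some $(\bar v,\bar r)$, and let $\bar y^k$ be the corresponding limit of $y^k(S_j)$.

\textit{Step 1: the limit consists of clusters.} Fix $k\le n$ and $\rho,\eps>0$. Choose $D$ with $\P(D_j>D)\le\eps$ for all $j$. By \eqref{rig1} there is a compact set $K\subset E_k$ such that
\[
\P\bigl(r_i(S_j)<\rho\text{ for all }i<k,\ \ y^k(S_j)\notin K\bigr)\le\eps.
\]
This event is described by an open set, so the same bound holds in the limit. Hence $\bar y^k\in E_k$ almost surely on the event $\{\bar r_i<\infty\text{ for all }i<k\}$. On the other hand, $\P(\bar y^n\in E_n)=0$ by (i). So almost surely some $\bar r_i$ is infinite, and the measures
\[
\nu_k(B):=\P(\bar y^k\in B,\ \bar r_k=\infty),\qquad B\subset E_k,\quad1\le k<n,
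\]
have total mass $\sum_k\nu_k(E_k)=1$.

\textit{Step 2: $\nu_k$ is invariant for the $k$-cluster.} Fix $u\in[0,1]$, $\eps>0$, and continuous functions $f,g\colon E_k\to[0,1]$ with compact support. Let $\chi_\rho$ be a continuous function with $\I_{[\rho+1,\infty]}\le\chi_\rho\le\I_{[\rho,\infty]}$. Choose $D$ as in Step 1.

Let $Y$ be the $k$-cluster started at $y^k(S_j)$ and driven by $w_1(S_j+\cdot)-w_1(S_j)$. This noise is independent of $X^j_{S_j}$. By \eqref{clusterH} there is a compact set $K'\subset E_k$ such that, from any point of the support of $g$, the cluster stays in $K'$ during $[0,1]$ with probability at least $1-\eps$.

The process $y^k(S_j+\cdot)$ solves the same equation as $Y$, with $V_k'(r_k)$ in place of $\sigma_k$. The noise is additive and the drift is locally Lipschitz. By Assumption~\ref{A:2} and Gronwall's lemma, for all sufficiently large $\rho$ we have
\[
|f(y^k(S_j+u))-f(Y_u)|\le\eps
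\]
whenever $Y$ stays in $K'$ during $[0,1]$ and $r_k\ge\rho$ on $[S_j,S_j+1]$.

Fix such a $\rho$. By \eqref{rig2} there is $\rho'$ such that the conditions $D_j\le D$, $g(y^k(S_j))>0$ and $r_k(S_j)\ge\rho'$ imply $r_k\ge\rho+1$ on $[S_j,S_j+1]$. Consequently,
\[
\E\bigl[f(y^k(S_j+u))\,\chi_\rho(r_k(S_j+u))\bigr]\ge
\E\bigl[(gP^k_uf)(y^k(S_j))\,\chi_{\rho'}(r_k(S_j))\bigr]-3\eps.
\]
The laws of $X^j_{S_j+u}$ and $X^j_{S_j}$ differ by $O(1/j)$ in total variation. The functions $f$ and $gP_u^kf$, extended by zero, are continuous on the compactification. Letting $j\to\infty$, we obtain
\[
\E\bigl[f(\bar y^k)\chi_\rho(\bar r_k)\bigr]\ge\nu_k(gP^k_uf)-3\eps.
\]
Now let $\rho\to\infty$, then $\eps\to0$, and then $g\uparrow1$. This gives $\nu_k(f)\ge\nu_k(P_u^kf)$. So $\nu_kP_u^k\le\nu_k$, and equality holds because the two measures have the same finite mass.

\textit{Step 3: the dissipation.} Applying Lemma~\ref{L:cluster} to each nonzero $\nu_k$, after normalization, we get
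\[
\E\gamma_1\bar v_1^2=\sum_{k=1}^{n-1}\nu_k(E_k)\Bigl(\frac{\gamma_1T_1}{m_1}+\frac{\sigma_k^2}{\gamma_1}\Bigr)\ge\frac{\gamma_1T_1}{m_1}+\frac{\min_i\sigma_i^2}{\gamma_1}.
\]
The reflection $q_i\mapsto-q_{n+1-i}$ preserves our assumptions and the hypotheses (i) and (ii). It gives the corresponding bound for $\bar v_n$, and we add the two.
\end{proof}

The next lemma joins the two regimes. If the dissipation is not already large, then the diameters are moderate and Lemma~\ref{L:typical} applies.

\begin{Lemma}\label{L:drift}
For every $c\in(0,c_*)$ there are $t_0,K,R>0$ such that
\[
\E_x(A_{t_0}\wedge K)\ge(\kappa+c)t_0\qquad\text{whenever }H(x)\ge R.
\]
\end{Lemma}
\begin{proof}
Suppose not. Then for every integer $j>2N$ there is a state $x_j$ with
\[
H(x_j)\ge j^3,\qquad\E_{x_j}(A_j\wedge j^2)<(\kappa+c)j.
\]
Let $X^j$ start at $x_j$, let $S_j$ be as in Lemma~\ref{L:typical}, and put $G_j:=\{A_j<j^2\}$. Then $\P(G_j)\to1$ and $\E(A_j\I_{G_j})\le(\kappa+c)j$. Averaging over $S_j$ gives
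\begin{align}
\E\bigl[\I_{G_j}\bigl(\gamma_1v_1(S_j)^2+\gamma_nv_n(S_j)^2\bigr)\bigr]&\le(\kappa+c)\frac j{j-2N},\label{av1}\\
\E\bigl[\I_{G_j}(A_{S_j+N}-A_{S_j-N})\bigr]&\le2N(\kappa+c)\frac j{j-2N}.\label{av2}
\end{align}
Hypothesis (ii) of Lemma~\ref{L:typical} follows from \eqref{av2} and \eqref{diamA}.

To check (i), stop $M$ when $A$ reaches $j^2$, and let $M^*$ be the supremum of the absolute value of the stopped martingale. By \eqref{ito} and Doob's inequality, $\E(M^*)^2\le8T_*j^2$. On $G_j$ we have $H(X^j_{S_j})\ge j^3-j^2-M^*$. So (i) holds.

Lemma~\ref{L:typical}, Fatou's lemma and \eqref{av1} now give $\kappa+c_*\le\kappa+c$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:1}]
Take $c:=c_*/2$, and let $t_0,K,R$ be given by Lemma~\ref{L:drift}. Let $0<\theta<1/(2T_*)$ and $\eta:=2\theta(1-2\theta T_*)$. Since $e^{-z}\le1-z+z^2/2$ for $z\ge0$, for $H(x)\ge R$ we have
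\[
\E_xe^{-\eta A_{t_0}}\le\E_xe^{-\eta(A_{t_0}\wedge K)}\le\exp\{-\eta(\kappa+c)t_0+\eta^2K^2/2\}.
\]
Lemma~\ref{L:exp} with $p=2$ yields
\[
e^{-\theta H(x)}\,\E_xe^{\theta H(X_{t_0})}\le\exp\bigl\{-\theta ct_0+\theta^2\bigl(2T_*(\kappa+c)t_0+K^2\bigr)\bigr\}.
\]
The right-hand side is less than one for all sufficiently small $\theta>0$. Thus \eqref{lyap} holds, and Proposition~\ref{P:harris} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:2}}\label{S:43}

In this section the ends are fixed and Assumption~\ref{A:3} holds. We show that a segment with bounded dissipation and bounded noise has bounded energy. To use Lemma~\ref{L:rigid}, we first have to control the force $F_0$ exerted by the wall. The idea is that a particle can rest deep inside the core only if all the bonds are equally compressed, and the distance between the walls forbids this.

\begin{Lemma}\label{L:wall}
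For every $D>0$ there is $b>a$ with the following property. If a solution on $[-1,1]$ satisfies
\[
D_{[-1,1]}\le D,\qquad\int_{-1}^1(v_1^2+v_n^2)\,dt\le D,
\]
then $r_0(0)\ge b$ and $r_n(0)\ge b$.
\end{Lemma}
\begin{proof}
By reflection it suffices to treat $r_0$. Suppose that there is a sequence of such solutions with $\rho_j:=r_0(0)\to a$. Put $\Lambda_j:=-V'(\rho_j)$. Let $\eps_j:=1$ if $a=-\infty$, and $\eps_j:=\rho_j-a$ otherwise. Put $\tau_j:=(\eps_j/\Lambda_j)^{1/2}$. By Assumption~\ref{A:3}, $\Lambda_j\eps_j^3\to\infty$; in the second alternative this is where $\alpha>2$ is used. Hence
\begin{equation}\label{scales}
\tau_j/\eps_j^2\to0,\qquad\tau_j/\eps_j\to0,\qquad\tau_j\to0.
\end{equation}
The functions $\Phi_j(z):=-V'(\rho_j+\eps_jz)/\Lambda_j$ converge uniformly near $z=0$ to $e^{-c_1z}$ or to $(1+z)^{-\alpha-1}$. Moreover, $V'$ is bounded away from the endpoint $a$, so for every $\eta\in(0,1)$
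\begin{equation}\label{separate}
\limsup_j\sup_{z\ge\eta}\Phi_j(z)<1<\liminf_j\inf_{z\le-\eta}\Phi_j(z),
\end{equation}
where $z$ ranges over the domain of $\Phi_j$.

Omitting the index $j$, define
\[
\tilde q_i(t):=\frac{q_i(\tau_jt)-q_i(0)}{\eps_j},\qquad
\tilde r_i(t):=\frac{r_i(\tau_jt)-\rho_j}{\eps_j},\qquad R_i:=\Phi_j(\tilde r_i).
\]
In the rest of the proof, limits and $o(1)$ terms are uniform on bounded time intervals. By \eqref{oneside}, \eqref{impulse} and \eqref{scales},
\begin{equation}\label{resc}
m_i\bigl(\tilde q_i'(t)-\tilde q_i'(s)\bigr)=\int_s^t(R_{i-1}-R_i)\,du+o(1),\qquad R_i\ge-o(1).
\end{equation}
We have $\tilde r_0=\tilde q_1$ and $|\tilde q_1(t)|\le(D\tau_j|t|)^{1/2}/\eps_j\to0$.

Let $1\le i\le n$, and suppose that $\tilde q_i\to0$ and $\tilde r_{i-1}\to0$. We show that $\tilde r_i\to0$. Since $R_{i-1}\to1$, \eqref{resc} shows that $\tilde q_i$ is $(2\delta/m_i+o(1))$-concave on intervals of length $2\delta$. As $\delta>0$ is arbitrary, Lemma~\ref{L:conc}(a) gives $\tilde q_i'\to0$. Using \eqref{resc} again, we get
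\begin{equation}\label{meanforce}
\int_s^tR_i\,du\to t-s.
\end{equation}

Fix a bounded interval. On it $\tilde r_i$ is $B$-concave, with $B$ independent of $j$. For $i<n$ this follows from \eqref{meanforce} and equation \eqref{resc} for $\tilde q_{i+1}$. For $i=n$ it follows from $\tilde r_n'=-\tilde q_n'$.

Fix $\delta,\eta\in(0,1)$. By \eqref{separate} and \eqref{meanforce}, for large $j$ every subinterval of length $\delta$ contains a time with $\tilde r_i\ge-\eta$ and a time with $\tilde r_i\le\eta$. Let $t$ be at distance at least $4\delta$ from the endpoints. Lemma~\ref{L:conc}(b), applied to times of the first kind on both sides of $t$, gives
\[
\tilde r_i(t)\ge-\eta-2B\delta.
\]
The same bound holds at $t+3\delta$. Now choose $s\in[t+\delta,t+2\delta]$ with $\tilde r_i(s)\le\eta$, and apply Lemma~\ref{L:conc}(b) to the points $t<s<t+3\delta$. The weight of $t$ is at least $1/3$, so
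\[
\tilde r_i(t)\le6\eta+15B\delta.
\]
Hence $\tilde r_i\to0$. If $i<n$, then also $\tilde q_{i+1}=\tilde q_i+\tilde r_i-\tilde r_i(0)\to0$, and the induction continues.

We conclude that $\tilde r_i(0)\to0$ for all $0\le i\le n$. Therefore
\[
\ell=\sum_{i=0}^nr_i(0)=(n+1)\rho_j+o(\eps_j)\to(n+1)a,
\]
contrary to Assumption~\ref{A:3}.
\end{proof}

\begin{Lemma}\label{L:observe}
Let $J:=[-N-2,N+2]$. For every $D>0$ there is $C>0$ such that every solution on $J$ with
\[
D_J\le D,\qquad\int_J(v_1^2+v_n^2)\,dt\le D
\]
satisfies $H(X_s)\le C$ for some $s\in[-1,1]$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{L:wall}, $r_0,r_n\ge b>a$ on $[-N-1,N+1]$. In particular $|F_0|\le C$ there. We claim that for some $s\in[-1,1]$
\begin{equation}\label{short}
r_i(s)\le C,\qquad0\le i\le n.
\end{equation}
If $a$ is finite, this holds at all times, because $\sum_ir_i=\ell$.

Let $a=-\infty$, and put $Z:=\sum_i(r_i)_-$, where $r_-:=\max(-r,0)$. Then
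\[
|q_i|\le\sum_l|r_l|=\ell+2Z.
\]
By Assumption~\ref{A:3} and \eqref{oneside}, $(r_-)^2\le C-V'(r)$ for all $r$. Let $\psi$ be a smooth function with values in $[0,1]$, supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$. Then $|(\psi^4)''|\le C\psi^2$. We multiply \eqref{main} by $\psi^4$ and integrate by parts. The friction and the noise contribute at most $C$, since $D_J\le D$. This gives
\[
\Bigl|\int\psi^4(F_i-F_{i-1})\,dt\Bigr|\le C+C\int\psi^2Z\,dt,\qquad1\le i\le n.
\]
Since $F_0$ is bounded, each $|\int\psi^4F_i\,dt|$ satisfies a bound of the same form. Therefore
\[
\int\psi^4Z^2\,dt\le C\sum_{i=0}^n\int\psi^4(C-F_i)\,dt\le C+C\Bigl(\int\psi^4Z^2\,dt\Bigr)^{1/2}.
\]
So $\int\psi^4Z^2\,dt\le C$. Hence $Z(s)\le C$ for some $s\in[-1/2,1/2]$, and \eqref{short} follows.

Now apply Lemma~\ref{L:rigid} with $k=n$ on $[s-N,s+N]$. It bounds the kinetic energy and the energy of the bonds $1,\dots,n-1$ at time $s$. The remaining two bonds have lengths in $[b,C]$.
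\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Put $t_0:=2N+4$. We claim that $A_{t_0}\to\infty$ in probability as $H(x)\to\infty$.

Fix $K,\eps>0$. Stop $M$ when $A$ exceeds $K$. By Doob's inequality there is $D>0$, independent of $x$, such that with probability at least $1-\eps$ the stopped martingale is bounded by $D$ in absolute value and the diameters of $w_1,w_n$ on $[0,t_0]$ are at most $D$. Suppose that this event occurs and that $A_{t_0}\le K$. Then \eqref{ito} gives
\[
H(X_s)\ge H(x)-K-D\qquad\text{for all }s\le t_0.
\]
On the other hand, \eqref{diamA} and Lemma~\ref{L:observe} give $H(X_s)\le C$ for some $s\le t_0$, where $C$ depends on $K$ and $D$ but not on $x$. These two bounds are incompatible for large $H(x)$. So $\P_x(A_{t_0}\le K)\le\eps$ for such $x$, which proves the claim.

Given $\theta\in(0,1/T_*)$, choose $p>1$ with $p\theta T_*<1$. By the claim and Lemma~\ref{L:exp}, the upper limit in \eqref{lyap} equals zero. The theorem follows from Proposition~\ref{P:harris}.
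\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} F.~Bonetto, J.~L.~Lebowitz, L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \textit{Mathematical Physics 2000}, Imperial College Press, 2000, 128--150.

\bibitem{BS} O.~Butkovsky, M.~Scheutzow. Invariant measures for stochastic functional differential equations. \textit{Electron. J. Probab.} 22 (2017).

\bibitem{Car} P.~Carmona. Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths. \textit{Stochastic Process. Appl.} 117 (2007), 1076--1092.

\bibitem{CE} N.~Cuneo, J.-P.~Eckmann. Non-equilibrium steady states for chains of four rotors. \textit{Comm. Math. Phys.} 345 (2016), 185--221.

\bibitem{CEHR} N.~Cuneo, J.-P.~Eckmann, M.~Hairer, L.~Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \textit{Electron. J. Probab.} 23 (2018).

\bibitem{CEP} N.~Cuneo, J.-P.~Eckmann, C.~Poquet. Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors. \textit{Nonlinearity} 28 (2015), 2397--2421.

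\bibitem{EH} J.-P.~Eckmann, M.~Hairer. Non-equilibrium statistical mechanics of strongly anharmonic chains of oscillators. \textit{Comm. Math. Phys.} 212 (2000), 105--164.

\bibitem{EPR} J.-P.~Eckmann, C.-A.~Pillet, L.~Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \textit{Comm. Math. Phys.} 201 (1999), 657--697.

\bibitem{EK} S.~N.~Ethier, T.~G.~Kurtz. \textit{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{FMM} G.~Fayolle, V.~A.~Malyshev, M.~V.~Menshikov. \textit{Topics in the Constructive Theory of Countable Markov Chains}. Cambridge University Press, 1995.

\bibitem{Hai} M.~Hairer. A probabilistic argument for the controllability of conservative systems. arXiv:math-ph/0506064, 2005.

\bibitem{HM} M.~Hairer, J.~C.~Mattingly. Slow energy dissipation in anharmonic oscillator chains. \textit{Comm. Pure Appl. Math.} 62 (2009), 999--1032.

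\bibitem{Hat} T.~Hatano. Heat conduction in the diatomic Toda lattice revisited. \textit{Phys. Rev. E} 59 (1999), R1--R4.

\bibitem{HeM} D.~P.~Herzog, J.~C.~Mattingly. Ergodicity and Lyapunov functions for Langevin dynamics with singular potentials. \textit{Comm. Pure Appl. Math.} 72 (2019), 2231--2255.

\bibitem{Hor} L.~H\"ormander. Hypoelliptic second order differential equations. \textit{Acta Math.} 119 (1967), 147--171.

\bibitem{IK} K.~Ichihara, H.~Kunita. A classification of the second order degenerate elliptic operators and its probabilistic characterization. \textit{Z. Wahrsch. Verw. Gebiete} 30 (1974), 235--254.

\bibitem{LLP} S.~Lepri, R.~Livi, A.~Politi. Thermal conduction in classical low-dimensional lattices. \textit{Phys. Rep.} 377 (2003), 1--80.

\bibitem{LM} Y.~Lu, J.~C.~Mattingly. Geometric ergodicity of Langevin dynamics with Coulomb interactions. \textit{Nonlinearity} 33 (2020), 675--699.

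\bibitem{MT} S.~Meyn, R.~L.~Tweedie. \textit{Markov Chains and Stochastic Stability}, 2nd ed. Cambridge University Press, 2009.

\bibitem{RT} L.~Rey-Bellet, L.~E.~Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \textit{Comm. Math. Phys.} 225 (2002), 305--329.

\bibitem{RLL} Z.~Rieder, J.~L.~Lebowitz, E.~Lieb. Properties of a harmonic crystal in a stationary nonequilibrium state. \textit{J. Math. Phys.} 8 (1967), 1073--1078.

\end{thebibliography}

\end{document}
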